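\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bK}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bD}{\mathbf D}
\newcommand{\bI}{\mathbf I}
\newcommand{\en}{\mathbf e_n}
\newcommand{\zz}{\langle z\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[De Giorgi's conjecture for degenerate potentials]{De Giorgi's conjecture for Ginzburg-Landau energies with degenerate double-well potentials}
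\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Allen-Cahn equation $\Delta u=W'(u)$ for double-well potentials with degenerate minima, such as
\[
W(u)=(1-u^2)^m,\qquad m>2.
\]
We prove that stable solutions $|u|\le1$ in $\R^n$ are one-dimensional when $n\le7$, and that monotone solutions are one-dimensional when $n\le8$. Nothing is assumed about energy growth, minimality or limits at infinity. For these potentials Savin and Zhang established density estimates for minimizers. The two symmetry statements were recently proved for the classical quartic potential.
\end{abstract}

\maketitle

\section{Introduction}
Transitions between two pure phases $\pm1$ are modeled by critical points $u:\R^n\to[-1,1]$ of the Ginzburg-Landau energy
\[
J(u,\Omega)=\int_\Omega\Big\{\frac12|\nabla u|^2+W(u)\Big\}dx,
\]
that is, by solutions of the Allen-Cahn equation
\begin{equation}\label{AC}
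\Delta u=W'(u).
\end{equation}
The classical choice is $W(u)=\frac14(1-u^2)^2$. Seen from far away the transition region resembles a minimal surface. By analogy with the Bernstein problem, De Giorgi conjectured that a solution with $\partial_nu>0$ depends on one variable only if $n\le8$.

Here we study potentials that vanish to higher order at the wells. We assume throughout that:
\begin{itemize}
\item $W(t)=(1-t^2)^ma(t)$, where $m>2$ is real and $a\in C^\infty([-1,1])$ is positive;
\item $W'$ has exactly one zero $t_0$ in $(-1,1)$, and $W''(t_0)<0$.
\end{itemize}
The heteroclinic solution $g$ is given by $g'=\sqrt{2W(g)}$, $g(0)=t_0$. Its energy density decays only polynomially:
\[
g'(t)^2\sim|t|^{-q},\qquad q:=\frac{2m}{m-2}>2.
\]
As a result, two transition layers at distance $d$ attract each other with a force of size $d^{-q}$, and the linearized operator at $g$ has no spectral gap.

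Stable solutions in $\R^2$ and monotone solutions in $\R^3$ are one-dimensional for general nonlinearities \cite{GG,AC,AAC}. In higher dimensions, the theory for nondegenerate wells was built in three stages:
\begin{itemize}
\item[(1)] \emph{Minimizers.} Using $\Gamma$-convergence \cite{Mo87} and the density estimates of Caffarelli and C\'ordoba \cite{CC}, Savin \cite{S} classified minimizers for $n\le7$, and monotone solutions with limits $\pm1$ for $n\le8$. Another proof is due to Wang \cite{Wa}.
\item[(2)] \emph{Stable solutions with $J(u,B_R)\le CR^{n-1}$.} These were classified by Florit-Simon and Serra \cite{FS} for $n=4$, and by Liu, Luo, Wang, Wei, Wei and Wu \cite{L2} for $n\le7$. Both works build on the analysis of exponentially interacting layers by Wang and Wei \cite{WW}.
\item[(3)] \emph{All stable solutions.} For the quartic potential the case $n=3$ was settled in \cite{L1,CFFFS}, and the case $n\le7$ in a preprint of OpenAI \cite{OAI}. This gives De Giorgi's conjecture for $n\le8$. Both dimension ranges are optimal for that potential \cite{PW,DKW}.
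\end{itemize}

Much less is known for degenerate wells. Dipierro, Farina and Valdinoci \cite{DFV} proved density estimates for a range of exponents $m$. Savin and Zhang \cite{SZh} obtained them for minimizers and every $m$, and proposed extending the classical theory to this setting. The convergence of interfaces of general critical points was studied very recently by Chen, Dai and Li \cite{CDL}. Our main result is the degenerate counterpart of (3).

\begin{definition}
A solution $u\in C^2(\R^n,[-1,1])$ of \eqref{AC} is stable if $\cQ(\phi,\phi)\ge0$ for all $\phi\in C^1_c(\R^n)$, where
\[
\cQ(\phi,\tilde\phi)=\int\big\{\nabla\phi\cdot\nabla\tilde\phi+W''(u)\phi\tilde\phi\big\}dx.
\]
\end{definition}

\begin{theorem}\label{main}
Let $n\le7$ and let $u:\R^n\to[-1,1]$ be a stable solution of \eqref{AC}. Then $u\equiv\pm1$, or $u(x)=g(\omega\cdot x-b)$ for a unit vector $\omega$ and some $b\in\R$.
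\end{theorem}

\begin{remark}
Minimizers are stable, so the counterparts of (1) and (2) for $n\le7$ are included.
\end{remark}

The proof uses two deep results on minimal hypersurfaces: Wickramasekera's regularity theorem and the stable Bernstein theorem. For $n=7$ the latter is in the recent preprint of Hong, Li and Wang \cite{HLW}. Together they show that blow-downs with locally bounded energy are unions of parallel hyperplanes. Formally, the distance between two such layers solves $\Delta d=c\,d^{-q}$. Stable solutions of this equation are excluded in low dimensions by testing with negative powers of $d$, as in \cite{EGG}. The difficulty is that there may be arbitrarily many layers, joined by necks of all sizes.

The main new idea is to replace $\log d$ by
\[
\ell(x)\approx-\frac1{s-n+1}\log\int_{\text{other layers}}\frac{\frac12|\nabla u|^2+W(u)}{|x-y|^{s}}\,dy,\qquad s\gg1.
\]
The kernel counts distant layers with their multiplicity. Hence at the scale $\exp\ell(x)$ the energy is locally bounded, and the solution is nearly flat whenever this scale is large. Moreover, the conservation of the stress-energy tensor shows that $\ell$ is superharmonic along the layers, up to the attraction between them and a small multiple of the curvature. This requires no regularity of the other layers and no Toda reduction. A function measuring the proximity of layers, a penalized reach, is also central in \cite{OAI}. Our computation is an integral relative of the two-point maximum principles of Andrews and Brendle \cite{An,Br}.

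Finally, we deduce De Giorgi's conjecture for degenerate potentials.

\begin{theorem}\label{main2}
Let $n\le8$ and let $u:\R^n\to[-1,1]$ solve \eqref{AC} with $\partial_nu>0$. Then $u(x)=g(\omega\cdot x-b)$ for a unit vector $\omega$ and some $b\in\R$.
\end{theorem}

\begin{remark}
The papers \cite{DFV,SZh} also allow the gradient term $|\nabla u|^p$. We treat only $p=2$.
\end{remark}

\section{Proof of Theorem~\ref{main}}
The proof has eight steps. We write $N=n-1$ and $x=(x',x_n)$. Adding variables if necessary, we assume $n\ge3$. The constant $t_0$ is unstable, so we only consider nonconstant stable solutions, and these satisfy $|u|<1$. Constants that depend only on $n$ and $W$ are called universal and are denoted by $c,C$. We fix an even function $\chi\in C_c^\infty((-2,2))$ that equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$.

\subsection{The quantities $z$, $P$ and $\cK$}
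Write $u=g(z)$ and set
\[
h=g'(z),\quad k=\frac{g''}{g'}(z),\quad v=1-|\nabla z|^2,\quad\Sigma=\{z=0\},\quad\zz=1+|z|.
\]
By the assumptions on $W$, $h^2$ is comparable to $\zz^{-q}$, and $zk\to-q/2$, $z^2k'\to q/2$ as $|z|\to\infty$. In particular $\zz^2h^2\le C$. Modica's estimate \cite{Mo85} says that $v\ge0$. Equation \eqref{AC} and Bochner's formula give
\begin{equation}\label{z}
\Delta z=kv,\qquad-\tfrac12\dv(h^2\nabla v)=h^2\big(|D^2z|^2+k'v(1-v)\big).
\end{equation}
Interior estimates on balls of radius $\zz/2$ give $|D^2z|\le C/\zz$, together with the corresponding $C^{2,1/2}$ bound.

Let $\nu=\nabla u/|\nabla u|$, chosen arbitrarily at critical points, and let
\[
\Pi=I-\nu\otimes\nu,\quad d\mu=|\nabla u|^2dx,\quad e=\tfrac12|\nabla u|^2+W(u),\quad P=W(u)-\tfrac12|\nabla u|^2=\tfrac12h^2v.
\]
The stress-energy tensor satisfies
\begin{equation}\label{T}
T=eI-\nabla u\otimes\nabla u=|\nabla u|^2\Pi+PI,\qquad\dv T=0,\qquad0\le T\le eI.
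\end{equation}
Note that $h^2/2\le e\le h^2$. With $\sigma=\int_\R g'^2$, we define
\[
\Theta(x,r)=\frac1{\sigma|B_1^N|r^N}\int_{B_r(x)}e,\qquad\cK=h^2\Big(|D^2z|^2+\frac{v^2}{\zz^2}\Big).
\]

\begin{lemma}\label{basic}
\emph{(a)} $|z|\le\dist(\cdot,\Sigma)\le C\zz$.

\emph{(b)} If $\psi\ge0$ is convex, then $r^{-N}\int_{B_r(x)}\psi e$ is nondecreasing in $r$. In particular so is $\Theta(x,r)$.
\end{lemma}
\begin{proof}
(a) The first inequality holds because $|\nabla z|\le1$. Suppose that $z>0$ in $B_r(x)$. Let $\phi_1$ be the first Dirichlet eigenfunction of a ball of large universal radius. Then $t_0+\epsilon\phi_1$ is a subsolution for $0<\epsilon\le c$, and increasing $\epsilon$ shows that $u\ge t_0+c$ in $B_{r-C}(x)$. There $\Delta(1-u)\ge c(1-u)^{m-1}$. For large $r$ the Keller-Osserman bound gives $1-u(x)\le Cr^{-2/(m-2)}$, that is, $z(x)\ge cr$. The case $z<0$ is the same.

(b) Take $x=0$ and $\psi$ smooth. Let $\varphi\ge0$ have compact support and $\nabla\varphi=-\varrho(|y|/r)y$, with $\varrho\ge0$ nonincreasing. Test \eqref{T} with $\psi\nabla\varphi-\varphi\nabla\psi$. Since $\operatorname{tr}T\ge Ne$,
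\[
0\le\int\psi\,T:D^2\varphi\le\int\psi e\Big(-N\varrho-\frac{|y|}r\varrho'\Big)=r^{N+1}\frac d{dr}\Big(r^{-N}\int\psi e\varrho\Big).\qedhere
\]
\end{proof}

The next lemma strengthens the Sternberg-Zumbrun inequality \cite{SZ},
\begin{equation}\label{SZ}
\int h^2|\Pi D^2z|^2\eta^2=\int|\nabla\nu|^2\eta^2d\mu\le\int|\nabla\eta|^2d\mu.
\end{equation}
Related estimates for nondegenerate wells appear in \cite{To,L2}.

\begin{lemma}\label{stab}
For every compactly supported Lipschitz function $\eta$ we have $\int\cK\eta^2\le C\int h^2|\nabla\eta|^2$.
\end{lemma}
\begin{proof}
Since $\Delta h-W''(u)h=-k'vh$, the test function $h\eta$ gives $-\int h^2k'v\eta^2\le\int h^2|\nabla\eta|^2$. Multiplying the second equation of \eqref{z} by $\eta^2$, we get
\[
\int h^2(|D^2z|^2-k'v^2)\eta^2\le\int h^2\big(2|\eta||\nabla\eta||D^2z|+|\nabla\eta|^2\big).
\]
Now $|kv|=|\Delta z|\le|D^2z|+C|\Pi D^2z|$, and $z^2(k^2-k')\to\frac q2(\frac q2-1)>0$. Adding a large multiple of \eqref{SZ}, we find a universal $z_0$ such that
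\begin{equation}\label{K1}
\int\cK\eta^2\le C\int h^2|\nabla\eta|^2+C\int_{\{|z|\le z_0\}}P^2\eta^2.
\end{equation}
Given $\epsilon>0$, choose $b\in C_c^1(\R)$ with $b'\ge1$ on $[-z_0,z_0]$ and $b'\ge-\epsilon$ everywhere. We integrate $\dv(P^2b(z)\eta^2\nabla z)$, using $\nabla P\cdot\nabla z=|\nabla u|^2\,\Pi:D^2z$, the bound $P^2\le C\cK$, and \eqref{SZ}. This gives
\begin{align*}
\int_{\{|z|\le z_0\}}P^2\eta^2&\le C\epsilon\int\cK\eta^2+C_\epsilon\int h^2|\nabla\eta|^2+C_\epsilon\int_{\{z\in\spt b\}}vP^2\eta^2\\
&\le C\epsilon\int\cK\eta^2+C_\epsilon\int h^2|\nabla\eta|^2+C_\epsilon\int_E\eta^2,
\end{align*}
where $E=\{z\in\spt b,\ v\ge c_\epsilon\}$.

For $x\in E$ we have $\int_{B_1(x)}|\nabla\nu|^2d\mu\ge c'_\epsilon$. Otherwise compactness yields a stable solution with $\nabla\nu=0$ in a ball and $v>0$ at its center. By unique continuation it is one-dimensional, so $P$ is a positive constant. Then it is periodic or equal to $t_0$, and hence unstable. Since $|\nabla\nu||\nabla u|\le C$, Poincar\'e's inequality on unit balls and \eqref{SZ} now give $\int_E\eta^2\le C_\epsilon\int h^2|\nabla\eta|^2$. We conclude from \eqref{K1} by taking $\epsilon$ small.
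\end{proof}

\begin{lemma}\label{thin}
If $1/r\le\delta\le1$, then
\[
\int_{B_r(x)\cap\{|z|\le\delta r\}}P\le C\delta\int_{B_{2r}(x)}(r^2\cK+P).
\]
\end{lemma}
\begin{proof}
We may assume that $|z|\le4r$ in $B_{2r}(x)$. Define $\varrho$ by $\varrho'(t)=\chi(t/\delta r)$ and $\int g'^2\varrho=0$, and let $b(t)=g'(t)^{-2}\int_t^\infty g'^2\varrho$. Then $b'+2kb=-\varrho$, $|b(z)|\le C\delta r\zz$ and $|b'|\le C\delta r$. Let $\varphi=\chi(|\cdot-x|/r)$. Multiply the second equation of \eqref{z} by $2b(z)\varphi$ and integrate by parts twice:
\[
\int h^2v\varphi\big[(1-v)\varrho'-kb'v\big]=2\int h^2b\varphi|D^2z|^2+\int h^2v\big[2(b'+kb)\nabla z\cdot\nabla\varphi+b\Delta\varphi\big].
\]
The terms containing $v^2$ or $|D^2z|^2$ are bounded by $C\delta r^2\int_{B_{2r}}\cK$. The last integral is bounded by $C\delta\int_{B_{2r}}P$. What remains is $2\int P\varrho'\varphi$.
\end{proof}

\subsection{Blow-down limits}
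We use the following two theorems, valid for $3\le n\le7$.
\begin{itemize}
\item[(R)] Let $V$ be a stationary integral $N$-varifold in $\R^n$ whose regular part is stable. Suppose that no tangent cone of $V$ is supported on three or more half-hyperplanes with a common boundary. Then $\spt V$ is a smooth embedded hypersurface. (See \cite{Wi}, and \cite{TW} for this formulation.)
\item[(B)] A complete, connected, two-sided, stable minimal hypersurface in $\R^n$ is a hyperplane. (See \cite{FCS,CL,CLMS,Ma,HLW} for $n=3,4,5,6,7$ respectively.)
\end{itemize}
The next lemma adapts arguments from \cite{HT,To,TW}.

\begin{lemma}\label{blow}
Let $u_j$ be stable solutions and $r_j\to\infty$, with $\sup_j\Theta_{u_j}(0,\rho r_j)<\infty$ for every $\rho$. Divide lengths by $r_j$ and masses by $r_j^N$. Along a subsequence the following hold.
\begin{itemize}
\item[(a)] Both $e\,dx$ and $\mu$ converge to $\sigma\|V\|$, where $V$ is a stationary integral varifold, and $\Sigma\to\spt V$ locally in Hausdorff distance. If $V$ is a hyperplane of multiplicity one, then $z$ has opposite signs on its two sides.
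\item[(b)] If $n\le7$, then after a rotation $V$ is a locally finite sum of hyperplanes $\{x_n=a_l\}$ with multiplicities $m_l\in\mathbb N$.
\item[(c)] Suppose that $V\ne0$ is such a sum, and call the components of $\R^n\setminus\spt V$ gaps. In a gap of width $d\in(0,\infty]$, the functions $z/r_j$ converge in $C^2_{loc}$ to a function of $x_n$, and $r_j^qP$ converges to the constant $c_\pm d^{-q}$. Here $c_\pm>0$ are universal and the sign is that of $z$.
\end{itemize}
\end{lemma}
\begin{proof}
In this proof constants may depend on the sequence and on $\rho$. Let $r=r_j$ and $B=B_{\rho r}$.

(a) Lemma \ref{stab} gives $\int_B\cK\le Cr^{N-2}$. Since $\zz^2h^2\le C$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{small}
\int_B\Big\{P+\zz h^2\big(|D^2z|+r^{-1}\big)\Big\}\le Cr^{N-1/2}.
\end{equation}
So $e\,dx$ and $\mu$ have the same limit. By \eqref{T}, the varifolds with weight $\mu/\sigma$ and planes $\nu^\perp$ converge to a stationary varifold $V$. The convergence of $\Sigma$ follows from Lemma \ref{basic}, because $\Theta(\cdot,1)\ge c$ on $\Sigma$.

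By the coarea formula there is a regular value $t\in(-1,1)$ of $z$ such that $M_j=\{z=t\}\cap B$ and its second fundamental form $A$ satisfy
\begin{equation}\label{level}
\int_{M_j}|A|\le Cr^{N/2}\Big(\int_B\cK\Big)^{1/2}\le Cr^{N-1},\qquad\int_{M_j}v=o(r^N).
\end{equation}
Let $b(z)=\int_{-\infty}^zg'^2-\sigma1_{\{z>t\}}$, so that $|b|\le C\zz h^2$. For a test function $\varphi=\varphi(x/r,\nabla z)$, \eqref{small} gives
\[
\int\varphi\,d\mu-\sigma\int_{M_j}\varphi|\nabla z|=-\int b(z)\dv(\varphi\nabla z)=o(r^N).
\]
Thus the rescaled $M_j$ converge to $V$ in $B_\rho$, and $V$ is integral by Allard's compactness theorem \cite{Al}.

We record an elementary fact. Suppose that $\varphi\in C^1(M_j)$ vanishes where $|\nu\cdot\omega|\le\frac12$. Let $m_\varphi$ be the function on $\omega^\perp$ obtained by summing $\varphi$ over each line parallel to $\omega$. Then, away from the projection of $\partial M_j\cap\spt\varphi$,
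\begin{equation}\label{BV}
\int|\nabla m_\varphi|\le\int_{M_j}|\nabla\varphi|.
\end{equation}
Suppose that $V=\{x_n=0\}$ with multiplicity one. Take $\varphi=\varphi(\nu_n)$ equal to $1$ for $|\nu_n|\ge\frac34$. By \eqref{level} and \eqref{BV}, $m_\varphi\to1$ strongly in $L^1$, while the area of $\{\varphi\neq1\}$ tends to $0$. So most vertical lines cross $M_j$ exactly once, transversally, and $z$ changes sign across $V$.

(b) Let $\mathfrak m$ be the limit of the rescaled measures $r^2|\nabla\nu|^2\mu$. Near a regular point of $V$, extend the unit normal to a smooth field $\bar\nu$. Test \eqref{T} with $|\nabla z|^2S\,\Pi\bar\nu$, where $S$ is a smooth compactly supported matrix field. The terms containing $P$ or the factor $\Pi\bar\nu$ vanish in the limit, by the Cauchy-Schwarz inequality. The other terms give
\[
\Big|\sigma\int S:A_V\,d\|V\|\Big|\le\Big(\sigma\int|S|^2d\|V\|\Big)^{1/2}\mathfrak m(\spt S)^{1/2}.
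\]
Hence $\sigma|A_V|^2\|V\|\le\mathfrak m$ on the regular part, which is therefore stable by \eqref{SZ}.

Suppose that some tangent cone consists of three or more half-hyperplanes with a common axis. By a diagonal argument this cone is itself a limit as in (a). Its axis has dimension $N-1$. So at some point of the axis the limit of $r^2\cK\,dx$ gives mass $O(\rho^{N-1})$ to small balls of radius $\rho$. After blowing up at that point we may assume, by \eqref{level}, that the rescaled $M_j$ converge to the cone in $B_2$ and that $\int_{M_j}|A|\to0$.

Let $\nu_1\ne\pm\nu_2$ be normals of two of the half-hyperplanes, and let $\epsilon$ be small. Apply \eqref{BV} with $\omega=\nu_i$ and with $\varphi$ a cutoff for the condition $|\nu-\nu_i|+|x\cdot\nu|\le\epsilon$. For a suitable sign of $\nu_i$, $m_\varphi$ converges in $L^1$ to a positive constant. Now slice $M_j$ by two-planes orthogonal to the axis. By Sard's theorem and the coarea formula, some slice is a smooth curve with $\int|A|\le\epsilon$ that contains points $p_1,p_2\in B_{C\epsilon}$ with $|\nu(p_i)-\nu_i|\le C\epsilon$. Along the component through $p_i$ the normal stays $C\epsilon$-close to $\nu_i$. These two almost straight arcs must meet, which is impossible.

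By (R), $\spt V$ is smooth and properly embedded, hence two-sided. By (B) its components are hyperplanes, and these are disjoint.

(c) In a gap, $r^{2/(m-2)}(1-|u|)$ converges to a solution $t$ of $\Delta t=ma_*t^{m-1}$, where $a_*=2^ma(\pm1)$. By Lemma \ref{basic}, $t$ is comparable to $\dist(\cdot,\spt V)^{-2/(m-2)}$. Such a solution is unique. Indeed, let $\kappa=\sup t_1/t_2$ for two of them. Rescaling about a maximizing sequence, we may assume that the supremum is attained, and then $\kappa^{m-1}\le\kappa$. Therefore $t=t(x_n)$, and
\begin{equation}\label{ode}
t''=ma_*t^{m-1},\qquad\lim r^qP=a_*t^m-\tfrac12t'^2=\text{constant}.
\end{equation}
If $d=\infty$ the constant is $0$. If $d<\infty$, then $t$ is even about the middle of the gap. So the constant is positive, and it is proportional to $d^{-q}$ by scaling.
\end{proof}

\subsection{Layers of multiplicity one}
Lemmas \ref{flat} and \ref{one} hold in every dimension. By Allard's theorem \cite{Al} there is $\epsilon_n>0$ such that a nonzero stationary integral varifold with density at most $1+\epsilon_n$ at infinity is a hyperplane of multiplicity one.

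\begin{lemma}\label{flat}
There is a universal $\epsilon_0>0$ with the following property. Suppose that $0\in\Sigma$, $\Theta(0,r/\epsilon_0)\le1+\epsilon_n$, and $\Sigma\cap B_r\subset\{|x_n|\le Hr\}$ with $H\le\epsilon_0$. Then
\[
|x_n|\le CH|x|+C(1+|x|)^{3/4}\qquad\text{on }\Sigma\cap B_r.
\]
\end{lemma}
\begin{proof}
We claim that for a universal $\vartheta$, if also $H\ge r^{-1/4}$, then
\[
\Sigma\cap B_{\vartheta r}\subset\{|x\cdot\omega|\le\tfrac12H\vartheta r\}\quad\text{for some unit vector with }|\omega-\en|\le CH.
\]
The lemma follows by iterating the claim at the radii $r_i=\vartheta^ir\ge\epsilon_0^{-4}$, with $H_0=\max\{H,r^{-1/4}\}$ and $H_{i+1}=\max\{H_i/2,r_{i+1}^{-1/4}\}$.

To prove the claim, consider a sequence with $\epsilon_0\to0$. Its blow-down at scale $r$ is $\{x_n=0\}$ with multiplicity one, and we may assume that $z>0$ above it. Let $\mathcal C=\{|x'|,|x_n|<r/4\}$ and $\Psi=\int_{-1}^u\sqrt{2W}$, so that $\nabla\Psi=h\nabla u$. Test \eqref{T} with $x_n\varphi^2\en$ for a cutoff $\varphi$. Since $|x_n|\le Hr+C\zz$ in $B_{r/2}$, we obtain
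\[
\int_{\mathcal C}|\nabla'u|^2\le\frac C{r^2}\int_{B_{r/2}}x_n^2e\le CH^2r^N+Cr^{N-1}\le CH^2r^N.
\]
Lemmas \ref{blow}(a) and \ref{basic}(a) give
\begin{gather*}
\frac12\int_{\mathcal C}(h-u_n)^2\le\int_{\mathcal C}(e-\partial_n\Psi)=o(r^N),\\
\int_{\mathcal C\cap\{|x_n|>2Hr\}}\big\{|\Psi-\sigma1_{\{x_n>0\}}|+|x_n|e\big\}=o(Hr^{n}).
\end{gather*}
In the variables $y=(x'/r,x_n/Hr)$, the function $\Psi$ is therefore bounded in $BV_{loc}$, and $\int W(u)dy\le C/(Hr)\to0$. Its limit is nondecreasing in $y_n$, so it equals $\sigma1_{\{y_n>\bar w(y')\}}$ for some $|\bar w|\le1$. The measures $r^{-N}e\,dx$ converge to the $y_n$-derivative of this limit.

Now test \eqref{T} with $\varphi(x'/r)\chi(8x_n/r)\en$. This gives $\int\chi u_n\nabla'u\cdot\nabla\varphi=O(r^{n-q})=o(Hr^N)$. Replacing $u_n$ by $h$ costs $o(Hr^N)$. Thus $\int\chi\nabla'\Psi\cdot\nabla\varphi=o(Hr^N)$, which shows that $\bar w$ is harmonic.

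Let $l$ be the affine approximation of $\bar w$ at $0$. The convex function
\[
\psi=\big(|x_n-Hr\,l(x'/r)|-C\vartheta^2Hr\big)^+
\]
satisfies $\int_{B_{2\vartheta r}}\psi e=o(Hr^n)$. Apply Lemma \ref{basic}(b) between the radii $1$ and $\vartheta r$. It gives $\psi=o(Hr)$ on $\Sigma\cap B_{\vartheta r}$, and the claim follows for small $\vartheta$.
\end{proof}

\begin{lemma}\label{one}
If $\Theta(0,\infty)\le1+\epsilon_n$, then $u=g(\omega\cdot x-b)$.
\end{lemma}
\begin{proof}
We may assume that some blow-down is $\{x_n=0\}$, with $z>0$ above it. Letting $r\to\infty$ in Lemma \ref{flat}, we get $|x_n-y_n|\le C(1+|x-y|)^{3/4}$ for all $x,y\in\Sigma$. Fix $\xi$ with $\xi_n>0$. By Lemma \ref{basic}(a),
\begin{equation}\label{ray}
\pm z(x\pm t\xi)\to\infty\quad\text{as }t\to\infty,\text{ uniformly on sets where $z(x)$ is bounded.}
\end{equation}
We use the sliding method, as in \cite{BHM}. Let $u^t=u(\cdot+t\xi)$. Choose $z_1$ so that $W'$ is strictly increasing on $[-1,g(-z_1)]$ and on $[g(z_1),1]$. Suppose that wherever $u^t<u$, both values lie in the same one of these intervals. Then $u^t\ge u$ everywhere. Otherwise a limit of translates along a maximizing sequence of $u-u^t$ gives $0\ge W'(u)-W'(u^t)>0$.

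For large $t$ this criterion applies, by \eqref{ray} used at a point of the segment $[x,x+t\xi]$ where $|z|\le z_1$, if there is one. Let $t_*\ge0$ be minimal such that $u^t\ge u$ for all $t\ge t_*$, and suppose that $t_*>0$. Then $u^{t_*}-u$ has a positive infimum on $\{|z|\le z_1+t_*|\xi|\}$. If not, the strong maximum principle produces a periodic limit of translates, contrary to \eqref{ray}. So the criterion also applies for $t$ slightly smaller than $t_*$, a contradiction. Hence $\partial_\xi u\ge0$ whenever $\xi_n>0$, and $u=g(x_n-b)$.
\end{proof}

\begin{lemma}\label{C1}
In Lemma \ref{blow}(b), suppose that $\{x_n=0\}$ has multiplicity one and lies at distance at least $\frac15$ from the other planes. There is a universal $c_0\le\frac1{10}$ such that, on $\{|x'|<\rho r_j,\ |x_n|<c_0r_j\}$ with $\rho$ fixed, $|\nabla z|\ge\frac12$ for large $j$ and $\nu\to\pm\en$ uniformly. Also $|\nabla z|\to1$ uniformly on subsets where $z$ is bounded.
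\end{lemma}
\begin{proof}
Take points $y_j$ in this set, with nearest points $x_j\in\Sigma$, and let $\rho_j=|x_j-y_j|$. If $\rho_j\ge cr_j$, the statement follows from Lemma \ref{blow}(c), because in the limit $v\le C|x_n|^q$. Suppose that $\rho_j=o(r_j)$. Since $\Theta(x_j,r_j/10)\to1$, Lemma \ref{flat} applies at $x_j$ with $r=\epsilon_0r_j/10$ and $H\to0$.

If $\rho_j\to\infty$, the blow-down at $x_j$ with scale $\rho_j$ is thus a horizontal plane, and Lemma \ref{blow}(c) gives $\nabla z(y_j)\to\pm\en$. If $\rho_j$ is bounded, the translates $u_j(x_j+\cdot)$ converge to $g(\pm x_n)$ by Lemmas \ref{one} and \ref{flat}, with the same conclusion.
\end{proof}

\subsection{The scale $\tau$ and the weight $w$}
From now on $n\le7$, and we assume for contradiction that $u$ is not of the form $g(\omega\cdot x-b)$. By Lemmas \ref{blow}(b) and \ref{one}, $2\le\Theta(0,\infty)\le\infty$. Let
\[
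\alpha=\tfrac74q,\qquad s_0=3n+2\alpha+q+1,
\]
and let $\beta>0$ be a small universal number. Further parameters are chosen in the order
\[
s\gg s_0,\qquad\eps\ll1,\qquad K\gg1\text{ and }\delta\ll1,\qquad\tau_0\gg1,\qquad L\gg1.
\]
It is essential that $c,C$ do not depend on $s$. Constants $C_s,c_s$ may depend on $s$, and $C_*$ may depend on all these parameters except $L$. We put $\Lambda=s-N$.

Define
\begin{gather*}
\Theta_s(x,r)=\frac1{\sigma|B_1^N|r^N}\int\min\Big\{1,\frac{r^s}{|x-y|^s}\Big\}e(y)\,dy=s\int_1^\infty\Theta(x,\rho r)\frac{d\rho}{\rho^{\Lambda+1}},\\
\tau(x)=\inf\big\{r+|x-y|:\ \Theta_s(y,r)\ge\tfrac32\big\}.
\end{gather*}
The function $\Theta_s$ is nondecreasing in $r$ and bounded by $Cr$. A hyperplane of multiplicity one contributes at most $s/\Lambda\le\frac54$ to it. The function $\tau$ is finite and $1$-Lipschitz. For a universal $C_0$,
\begin{equation}\label{tau}
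\tau\ge c,\qquad\Theta_s(x,\tau(x))\le\tfrac32,\qquad\Theta_s(x,C_0\tau(x))\ge\tfrac75.
\end{equation}
The last bound holds because $(r+|x-y|)^N\Theta_s(x,r+|x-y|)\ge r^N\Theta_s(y,r)$.

If $\tau(x_j)\to\infty$, then by \eqref{tau} Lemma \ref{blow} applies with centers $x_j$ and $r_j=\tau(x_j)$. We call the outcome a \emph{limit configuration}. In it, all quantities are normalized by the appropriate power of $\tau(x_j)$, and $\tau_\infty$ denotes the limit of $\tau$. Since $2(15/16)^{N/2}>\frac32$, at most one plane, counted with multiplicity, meets $B_{1/4}$.

Cover $\R^n$ by \emph{cells} $Q_i=B_{c_3\tau_i}(x_i)$, where $\tau_i=\tau(x_i)$, so that the balls $4Q_i$ have bounded overlap. The small universal constant $c_3$ is fixed in the next step. Let $\varphi_i$ be a subordinate partition of unity with $|D^j\varphi_i|\le C\tau_i^{-j}$ for $j\le2$.

For $R\ge\tau(0)$ set
\begin{gather*}
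\gamma(t)=\frac{2\alpha}{1+\beta(L-t)^+},\qquad F(t)=\exp\Big(-\int_0^t\gamma\Big),\\
\eta(x)=\Big(1+\frac{|x|^2}{R^2}\Big)^{-n/2},\qquad w=F(\log\tau)\,\eta^2.
\end{gather*}
Then $F''\ge(1-\beta)\gamma^2F$, and $\gamma(t)\le C/L$ for $t\le\frac45L$. Since $\tau\le R+|x|$, the weight $w$ is comparable to $w_i=w(x_i)$ on $4Q_i$. All estimates below are uniform in $R$. Let $\gamma_i=\gamma(\log\tau_i)$ and $S_i=w_i\tau_i^{N-q-1}$, and define the finite quantities
\[
\bK=\int w\cK,\quad\bP=\int\frac{wP}{\tau^2},\quad\bS=\sum_iS_i,\quad\bE=\int\frac{w}{\tau(R+|x|)^2},\quad\bD=\bK+\bP+\bS.
\]
The sum $\bS$ is comparable to $\int w\tau^{-q-2}$. Our goal is the inequality $\bS\le C_s\bE$.

For a function $\phi\ge0$ write $\phi_i^*=\int(1+|y-x_i|/\tau_i)^{-s_0}\phi(y)\,dy$, and let
\[
\cM_i=\tau_i^{2-n}(\tau^{-2})_i^*+\frac{\tau_i^{q+1}}{(R+|x_i|)^2}\ge c.
\]

\begin{lemma}\label{schur}
We have $\sum\gamma_iw_i\phi_i^*\le C\int w\phi$, and
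\[
\sum\cM_iS_i\le C(\bS+\bE),\qquad\sum\gamma_i^2\cM_iS_i\le C\Big(\sum\gamma_i^2S_i+\bE\Big).
\]
\end{lemma}
\begin{proof}
Fix $y$. There are at most $C2^{nb}$ cells with $\tau_i\sim2^a$ and $1+|y-x_i|/\tau_i\sim2^b$. For these cells $2^a\ge c2^{-b}\tau(y)$ and $\eta^2(x_i)\le C2^{2nb}\eta^2(y)$. Summing over such $a$, we have
\begin{align*}
\sum_a|F'|(a\log2)&\le C2^{2\alpha b}F(\log\tau(y)),\\
\sum_a2^{-qa}F(a\log2)&\le C2^{(2\alpha+q)b}\tau(y)^{-q}F(\log\tau(y)).
\end{align*}
The second bound also holds for $\gamma^2F$ in place of $F$, since its logarithmic derivative lies in $[-2\alpha,0]$. Now sum over $b\ge0$ and integrate in $y$.
\end{proof}

Consequently there is a universal $M$ such that
\begin{equation}\label{most}
\bS\le2\sum_{\cM_i\le M}S_i+\bE,\qquad\sum\gamma_i^2S_i\le2\sum_{\cM_i\le M}\gamma_i^2S_i+\bE.
\end{equation}
We call a sequence of cells \emph{tame} if $\tau_i\to\infty$ and $\cM_i$ stays bounded. The parameters $L$ and $R$ may vary along the sequence.

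\begin{lemma}\label{tame}
\emph{(a)} In the limit configuration of a tame sequence, all planes have multiplicity one, $\tau_\infty>0$, and $\eta/\eta(x_i)\to1$.

\emph{(b)} If moreover $\cM_i\le M$, then there is a gap of width between $c$ and $C$ whose two boundary planes and middle plane each contain a point of $B_C$ where $\tau_\infty\ge c$.

\emph{(c)} $\bD\le C_s(\bK+\bE)$.
\end{lemma}
\begin{proof}
(a) By Fatou's lemma $\tau_\infty^{-2}$ is locally integrable. On a multiple plane the Lipschitz function $\tau_\infty$ would vanish, which is then impossible. So near any point, $\limsup\Theta_s(\cdot,\rho)<\frac32$ for small $\rho$, and this gives $\tau_\infty>0$. The last assertion holds because $\tau_i=o(R+|x_i|)$.

(b) By \eqref{tau}, each cell $Q$ satisfies $\int_Qe\le C\int_Q\tau^{-1}$. Hence, in normalized units and for $\rho\ge1$,
\[
\int_{B_\rho}e\le C\rho\int_{B_{2\rho}}\tau^{-2}\le CM\rho^{s_0+1}.
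\]
So the complement of a universal ball $B_C$ contributes at most $\frac1{10}$ to $\Theta_s(0,C_0)$. By \eqref{tau}, at least two planes meet $B_C$. Next, if $\tau_\infty\le\epsilon$ on a horizontal unit disc in $B_{C+1}$, then $\int_{B_{C+2}}\tau_\infty^{-2}\ge c/\epsilon$. Thus each such disc contains a point where $\tau_\infty\ge c$. At such a point of a plane, no other plane is closer than $c/4$.

(c) Lemma \ref{thin}, with a small universal $\delta'$, gives
\[
\int_{Q_i}P\le C\delta'\int_{2Q_i}(\tau_i^2\cK+P)+C(\delta')\tau_i^{n-q}.
\]
Summing and absorbing, we get $\bP\le C(\bK+\bS)$.

Call $Q_{i'}$ a \emph{neighbor} of $Q_i$ if $|x_{i'}-x_i|\le C\tau_i$, $\tau_{i'}\ge c\tau_i$ and $w_{i'}\ge cw_i$. Each cell is a neighbor of at most $C$ cells. By \eqref{most}, it suffices to show that every cell with $\cM_i\le M$ has a neighbor with $\int_{Q_{i'}}\cK\ge c_s\tau_i^{N-q-1}$. Suppose this fails along a sequence. If $\tau_i\to\infty$, we contradict (b), because $v=1$ on the middle plane. If $\tau_i$ is bounded, a limit of translates has $v=0$ in a ball. By \eqref{z} and the strong maximum principle it equals $g(\omega\cdot x-b)$. Then $\Theta_s\le\frac54$, contrary to \eqref{tau}.
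\end{proof}

\subsection{A logarithmic distance $\ell$ between the layers}
Fix universal constants $C_1\gg1$, $c_1\ll1/C_1$, $c_2\ll c_1/C_1$ and $c_3\ll c_2$, and let
\[
\cN=\{\tau>\tau_0/4,\ |z|<c_2\tau\}.
\]
In a limit configuration centered at points of $\cN$, some plane passes within $Cc_2$ of the center. We call it the \emph{own plane} and take it to be $\{x_n=a_0=0\}$. Lemma \ref{C1} applies to it. We denote by $d_\pm\in[\frac15,\infty]$ the widths of the two adjacent gaps, and by $P_\pm$ the values of $P$ in them.

Let $x\in\cN$, and let $\lambda\in[\tau(x)/C_1,C_1\tau(x)]$ be a power of $2$. Put $\zeta_\lambda=\chi(z/c_1\lambda)$ on the component of $\{|z|<2c_1\lambda\}\cap B_{3K\lambda}(x)$ that contains $x$, and $\zeta_\lambda=0$ elsewhere. For large $\tau_0$, Lemmas \ref{basic}(a) and \ref{C1} show that this component is a slab about the own plane. In particular $\zeta_\lambda$ does not change near $\overline B_{2K\lambda}(x)$ when $x$ moves slightly. So the functions
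\[
\Phi_\lambda(x)=\int\Big[1-\chi\Big(\frac{|x-y|}{K\lambda}\Big)\zeta_\lambda(y)\Big]\frac{e(y)\,dy}{|x-y|^s},\qquad\ell_\lambda=-\frac1\Lambda\log\Phi_\lambda
\]
are smooth. The bracket vanishes for $|x-y|\le c_1\lambda/2$.

In a limit configuration, $\Phi_\lambda$ converges in $C^2$ to a function of $x_n$. Up to a nonnegative term of size $C_sK^{-\Lambda}$ in $C^2$, which comes from the own plane, this limit is
\[
\Phi^0(x_n)=\sigma b_s\sum_{l\ne0}\frac{m_l}{|x_n-a_l|^{\Lambda}}+\Phi^\infty,\qquad b_s=\int_{\R^N}\frac{dy'}{(1+|y'|^2)^{s/2}}.
\]
Here $\Phi^\infty\ge0$ accounts for the mass that escapes to infinity. It is a constant, because the derivatives of the kernel decay faster than the kernel. By \eqref{tau} and $\frac75>\frac54$, we have $C^{-\Lambda}\le\Phi^0\le C^\Lambda$ at the center, with $C$ independent of $C_1$. Hence, for large $K$ and $\tau_0$,
\begin{equation}\label{ell}
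|\ell_\lambda-\log\tau|\le C,\qquad|\ell_\lambda-\ell_{\lambda'}|\le s^{-3},\qquad\tau|\nabla\ell_\lambda|+\tau^2|D^2\ell_\lambda|\le C_s.
\end{equation}
On $\cN$ we define
\[
\ell=\min_\lambda\big\{\ell_\lambda+s^{-2}(\ell_\lambda-\log\lambda)^2\big\},\qquad\zeta=\chi\Big(\frac z{\delta\exp\ell}\Big),
\]
and we set $\zeta=0$ outside $\cN$. By \eqref{ell}, the minimum is attained only where $|\ell_\lambda-\log\lambda|\le1$. For large $C_1$ such $\lambda$ lie well inside the allowed range. Thus $\ell$ is locally the minimum of finitely many smooth functions. In a limit configuration, $\ell-\log\tau(x_j)$ converges to a function of $x_n$, and the gradients converge almost everywhere. Finally, put
\[
\kappa_\pm=\frac{\sigma b_s}{\Phi^0(0)}\sum_{\pm a_l>0}\frac{m_l}{|a_l|^\Lambda}\in[0,1],\qquad\Gamma=\sum_\pm\kappa_\pm\frac{P_\pm}{d_\pm}.
\]
The next lemma is the key estimate.

\begin{lemma}\label{key}
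Almost everywhere on $\{\zeta>0\}$ we have $\Pi:D^2\ell\le R_1+R_2$, where $R_1,R_2\ge0$ satisfy:
\begin{itemize}
\item[(a)] $\int_{Q_i}\zeta R_1\,d\mu\le\frac Cs\cK_i^*+\eps\,(\cK+P\tau^{-2})_i^*$ for every cell;
\item[(b)] $R_2\le C_*\tau^{-q-1}$, and in a limit configuration of cells that meet $\{\zeta>0\}$,
\[
\limsup\ \sup_{Q_i\cap\{\zeta>0\}}\sigma\tau_i^{q+1}R_2\le(1+\beta)\Gamma+\eps.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Fix a point $x$ and a minimizing $\lambda$. Take $x$ as the origin and write $\tau=\tau(x)$, $\Phi=\Phi_\lambda$. Let
\begin{gather*}
\omega=\nu(x),\qquad\Pi_0=I-\omega\otimes\omega,\qquad\theta(y)=|\Pi(y)\omega|=|\Pi_0\nu(y)|,\\
G=|y|^{-s},\qquad\tilde G=\chi(|y|/K\lambda)G,\qquad\varsigma=1-\chi(|y|/K\lambda)\zeta_\lambda,\\
Y=\nabla G-\zeta_\lambda\nabla\tilde G,\qquad Z=D^2G-\zeta_\lambda D^2\tilde G.
\end{gather*}
Then $\nabla\Phi(x)=-\int Ye$ and $D^2\Phi(x)=\int Ze$. Consider the vector field
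\[
X=(I-2\Pi_0)Y+X',\qquad X'=|\nabla z|^2\Big[\frac2{s+2}\,\theta^2\,Y-\frac{2n}s\,(Y\cdot\Pi\omega)\,\omega\Big].
\]
It is smooth, because $|\nabla z|^2\Pi$ is smooth, and it decays rapidly. By \eqref{T},
\[
\Pi_0:D^2\Phi(x)=\int\big(e\,\Pi_0:Z+T:DX\big).
\]
We insert $e=|\nabla u|^2+P$ and $T=|\nabla u|^2\Pi+PI$, and use $\Pi\nabla\zeta_\lambda=0$ and
\[
\Pi_0+\Pi-\Pi\Pi_0-\Pi_0\Pi=\theta^2\,\nu\otimes\nu+\Pi\omega\otimes\Pi\omega.
\]
The integrand becomes $|\nabla u|^2\mathcal G+\mathcal P$, where
\begin{align*}
\mathcal G&=\theta^2Z(\nu,\nu)+\Big(1-\frac{2n}s\Big)Z(\Pi\omega,\Pi\omega)+\frac{2\theta^2}{s+2}\,\Pi:Z+O\big(s^{-1}|Y|\,\theta\,|\Pi D^2z|\big),\\
\mathcal P&=P\Big[Z(\omega,\omega)-\nabla\zeta_\lambda\cdot(I-2\Pi_0)\nabla\tilde G+\dv X'+O\big(|\nabla z|^2\theta^2|Z|\big)\Big].
\end{align*}
The implied constants are universal. The last term of $\mathcal P$ comes from replacing $|\nabla z|^2$ by $1$ in $\mathcal G$. We note that
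\begin{equation}\label{Pterm}
|\mathcal P|\le C_s(\tau+|y|)^{-s}P\big(\tau^{-2}+\tau^{-1}|D^2z|\big).
\end{equation}

Outside the set $\mathcal Z=\{\zeta_\lambda>0,\ K\lambda\le|y|\le2K\lambda\}$ we have $Y=\varsigma\nabla G$ and $Z=\varsigma D^2G$. Let $p=y\cdot\nu/|y|$. Since $D^2G=sG|y|^{-2}\big((s+2)|y|^{-2}y\otimes y-I\big)$, the first three terms of $\mathcal G$ add up to at least
\[
\frac{s\varsigma G\theta^2}{|y|^2}\Big[(s+2)p^2-2+\frac{2n}s+2(1-p^2)-\frac{2N}{s+2}\Big]\ge\frac{\varsigma G\theta^2}{|y|^2}(s^2p^2+2).
\]
The fourth term is at least $-\varsigma G\theta^2|y|^{-2}-C\varsigma G|\Pi D^2z|^2$. Set
\[
\mathcal J=\int\frac{\varsigma G\theta^2p^2}{|y|^2}d\mu,\qquad\mathcal O=(K\tau)^{-s}\int_{\mathcal Z}\Big(\frac{\theta^2|\nabla u|^2}{(K\tau)^2}+\cK\Big).
\]
We have shown that
\begin{equation}\label{second}
\Pi_0:D^2\Phi\ge(s^2+1)\mathcal J+\int\mathcal P-C\int\varsigma Gh^2|\Pi D^2z|^2-C_s\mathcal O.
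\end{equation}

Next, test \eqref{T} with $\varsigma G\xi$, where $\xi\perp\omega$ is a constant unit vector:
\[
\int e\,\xi\cdot Y=\int(\xi\cdot\nu)(Y\cdot\nu)\,d\mu+\int P\tilde G\,\xi\cdot\nabla\zeta_\lambda.
\]
The last integral is at most $C_s\Phi\tau^{-q}$ in absolute value. So the Cauchy-Schwarz inequality gives
\begin{equation}\label{first}
|\Pi_0\nabla\Phi|^2/\Phi\le(s^2+\tfrac12)\mathcal J+C_s\mathcal O+C_s\Phi\tau^{-2q}.
\end{equation}
Combining \eqref{second} and \eqref{first} bounds $\Pi_0:D^2\ell_\lambda$ by $-\frac\Lambda{3s^2}|\Pi_0\nabla\ell_\lambda|^2$ plus the error terms. This negative term absorbs the term $2s^{-2}|\Pi_0\nabla\ell_\lambda|^2$ produced by the penalty in the definition of $\ell$. Therefore
\[
\Pi_0:D^2\ell\le\frac{1+2s^{-2}}{\Lambda\Phi}\Big[\int\big(C\varsigma Gh^2|\Pi D^2z|^2-\mathcal P\big)+C_s\mathcal O+C_s\Phi\tau^{-2q}\Big]^+.
\]
Let $R_1$ be the positive part of the contribution of $\mathcal O$ and of the integral over $\{|z|\le\delta\tau\}$. Let $R_2$ be the positive part of the rest.

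(a) There are three terms to estimate. For the first, we claim that if $|z(y)|\le2\delta\tau_i$, then
\begin{equation}\label{kernel}
\int_{Q_i}\zeta(x)\frac{\varsigma\,|x-y|^{-s}}{\Phi(x)}\,d\mu(x)\le C\Big(1+\frac{|y-x_i|}{\tau_i}\Big)^{-s_0},
\end{equation}
with $C$ independent of $s$. When $|y-x_i|\ge C\tau_i$, this follows from $\Phi\ge(C\tau)^{-\Lambda}$. Otherwise pass to a limit configuration. If $\varsigma\ne0$, then $y$ lies within $C\delta$ of a plane $\{x_n=a_l\}$ with $l\ne0$. In $Q_i$ the measure $\mu$ concentrates on the own plane, where $\Phi\ge\sigma b_s|a_l|^{-\Lambda}$. So the limit of the integral is at most $(|a_l|/|y_n|)^\Lambda\le2$. This proves \eqref{kernel} for large $\tau_0$, and the first term contributes at most $\frac Cs\cK_i^*$.

For the term $\mathcal P$ we use \eqref{Pterm}, the inequality $P|D^2z|\le\zz\cK$, and Lemma \ref{thin} on balls of radius $\tau_i$. Since $\tau(y)\le\tau_i+|y-x_i|$, its contribution is at most $C_s\delta(\cK+P\tau^{-2})^*_i$.

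For the term $\mathcal O$ we use Lemma \ref{C1}. The map $(y',z)$ is bi-Lipschitz from a region $\mathcal C\subset B_{CK\tau_i}(x_i)$, which contains $Q_i$ and the sets $\mathcal Z$, onto a cylinder. It takes $\mu$ to a measure comparable to $\zz^{-q}dy'dz$. This weight decreases with $|z|$, so Poincar\'e's inequality holds:
\[
\iint_{\mathcal C\times\mathcal C}|\nu(x)-\nu(y)|^2d\mu\,d\mu\le C(K\tau_i)^{N+2}\int_{\mathcal C}\cK.
\]
Hence $\mathcal O$ contributes at most $C_sK^{s_0-\Lambda}\cK_i^*$. This proves (a).

(b) On $\{|z|>\delta\tau\}$ the integrand is bounded by $C_*\tau^{-q-2}(\tau+|y|)^{-s}$. This gives the first bound and allows dominated convergence. In the limit $\omega=\pm\en$ and $z=z(y_n)$, so $\Pi D^2z$, $|\nabla z|\theta$ and $DX'$ tend to zero almost everywhere. Only $-\int P\,\partial_nY_n$ survives. In the coordinates of the limit configuration $|x_n|\le C\delta$, and
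\[
\int Y_n\,dy'=b_s(1-\zeta_\lambda)\,\partial_{y_n}|y_n-x_n|^{-\Lambda}+O(C_sK^{-\Lambda})\zeta_\lambda.
\]
Recall that $P$ is constant in each gap. The gaps that are not adjacent to the own plane therefore give a nonpositive contribution, by convexity. Each adjacent gap gives $\Lambda b_sP_\pm d_\pm^{-\Lambda-1}+O(C_s(\delta+K^{-1}))$. Since $\sigma b_sd_\pm^{-\Lambda}\le\kappa_\pm\Phi^0(0)$, we obtain (b).
\end{proof}

\subsection{Upper bound for the Dirichlet integral of $\ell$}
Let $\chi_0=1-\chi(2\tau/\tau_0)$ and
\[
\bI=\int(\gamma^2F)(\ell)\,|\Pi\nabla\ell|^2\,\eta^2\zeta\chi_0\,d\mu.
\]
Take $\psi=|F'(\ell)|\eta^2\zeta\chi_0$. The singular part of $D^2\ell$ is nonpositive, so \eqref{T} and \eqref{ell} give
\[
-\int T(\nabla\psi,\nabla\ell)\le\int\psi\,\Pi:D^2\ell\,d\mu+C_s\int\psi P\tau^{-2}.
\]
On the left, differentiating $|F'(\ell)|$ produces $\int F''T(\nabla\ell,\nabla\ell)\eta^2\zeta\chi_0$, where $F''\ge(1-\beta)\gamma^2F$. The term with $\nabla\eta$ is absorbed into this one at the cost of $C\bE$. The term with $\nabla\chi_0$ is at most $C_*\bS/L$, because $\gamma\le C/L$ where $\tau\le\tau_0$. This is how the small scales, where nothing is known about $u$, are controlled. On the right we use Lemmas \ref{key}(a), \ref{thin} and \ref{schur}. The result is
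\begin{equation}\label{upper}
(1-2\beta)\,\bI\le\sum_i\cA_i+\frac Cs\bK+C\eps\bD+C\bE,
\end{equation}
where
\[
\cA_i=\int\varphi_i\,|F'(\ell)|\,\eta^2\chi_0\big[\zeta R_2|\nabla u|^2+T(\nabla\zeta,\nabla\ell)\big]dx,\qquad|\cA_i|\le C_*\gamma_iS_i.
\]

Consider a tame sequence of cells that meet $\{\zeta>0\}$. Let $\bar\varphi$ be the integral of $\lim\varphi_i$ over the own plane, and let $F_0$ be the limit of $F(\ell)/F(\log\tau_i)$ on that plane. In the limit, $T(\nabla\zeta,\nabla\ell)=P_\pm\,\partial_n\zeta\,\partial_n\ell$, and $\zeta$ decreases from $1$ to $0$ on each side of the plane. The formula for $\Phi^0$ gives $\mp\partial_n\ell\le(1+\beta)\kappa_\pm/d_\pm+\eps$ on $\spt\zeta$. Together with Lemma \ref{key}(b) and $|F'|\le2\alpha F$, this yields
\begin{equation}\label{Alim}
\limsup\cA_i/S_i\le4\alpha(1+\beta)\,\bar\varphi F_0\Gamma+C\eps.
\end{equation}

\subsection{Lower bounds for the Dirichlet integral of $\ell$}
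To use stability we must remove the normal derivative of $\ell$. On $\cN'=\{\tau>2\tau_0,\ |z|<c_3\tau\}$ let $\bar\nu=\sum\varphi_i\nu(x_i)$. By Lemma \ref{C1}, $|\bar\nu-\nu|+\tau|\nabla\bar\nu|=o(1)$ as $\tau_0\to\infty$. Fix a universal $t_1$ with $\int_{-t_1}^{t_1}g'^2\ge(1-\beta/2)\sigma$. For $|t|\le t_1$, let $\pi_t(x)$ be the point of $\{z=t\}$ on the line $x+\R\bar\nu(x)$ that is nearest to $x$. Then $\|D\pi_t\|\le1+o(1)$. On each level set of $z$ the map $\pi_t$ is injective, with Jacobian $1+o(1)$.

Let $\tilde\ell$ be the average of $\ell\circ\pi_t$ over $|t|\le t_1$ with respect to $g'(t)^2dt$. Recall that $d\mu=g'(z)^2|\nabla z|\,d\mathcal H^Ndz$, and that $|\nabla z|=1-o(1)$ where $|z|\le t_1$. So Jensen's inequality gives
\begin{equation}\label{ext}
\int_{\cN'}\varrho\,|\nabla\tilde\ell|^2d\mu\le(1+\beta)\int\bar\varrho\,|\Pi\nabla\ell|^2\zeta\chi_0\,d\mu,
\end{equation}
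for any nonnegative weights with $\varrho\le\bar\varrho\circ\pi_t$ for all $|t|\le t_1$. Also $|\tilde\ell-\log\tau|\le C$, and $|\tilde\ell-\ell|\le C_s\delta$ on $\spt\zeta$. In every limit configuration, $\tau\nabla\tilde\ell\to0$.

\smallskip\noindent\emph{A rough test function.}
Let $\hat\chi=\chi(2z/c_3\tau)(1-\chi(\tau/2\tau_0))$ and $\hat\ell=\hat\chi\tilde\ell+(1-\hat\chi)\log\tau$. Then $|\nabla\hat\ell|\le\hat\chi|\nabla\tilde\ell|+C\tau^{-1}1_{\{\hat\chi<1\}}$. Where $\hat\chi<1$, either $h^2\le C\tau^{-q}$ or $\tau\le4\tau_0$. Apply Lemma \ref{stab} to $F(\hat\ell)^{1/2}\eta$, which is admissible by approximation. With \eqref{ext} we get
\begin{equation}\label{rough}
\bK\le C\bI+C\sum\gamma_i^2S_i+\eps\bS+C\bE.
\end{equation}

\smallskip\noindent\emph{A sharp test function.}
Let $f(t)=(1-\chi(3t/L))F(t)^{1/2}$ for $t\ge0$. Then $f=0$ for $t\le L/3$, $f^2=F$ for $t\ge2L/3$, and $f'^2\le\frac14(1+C\beta)\gamma^2F$. We now put
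\[
\psi=f(\tilde\ell)\eta\zeta,\qquad U=|\nabla u|,\qquad\Omega=\{\tau>\tau_0\}\setminus\{x\in\cN:|z|\le\delta\exp\ell\}.
\]
We have $W''(u)>0$ in $\Omega$, and $U>0$ on $\spt\psi$. For $\phi_0\in H^1(\R^n)$, let $\mathcal E\phi_0$ be the minimizer of $\int_\Omega|\nabla\phi|^2+W''(u)\phi^2$ over the closure of $\phi_0+C_c^\infty(\Omega)$ in this norm. The operator $\mathcal E$ is linear and preserves order.

Take $\phi=\mathcal E(\psi U)$. Since $\Delta U-W''(u)U=|\nabla\nu|^2U$, stability gives
\[
0\le\cQ(\phi,\phi)=\cQ(\psi U,\phi)\le\int_{\R^n\setminus\Omega}|\nabla\psi|^2d\mu-\sum_i\cB_i,
\]
where
\[
\cB_i=\cB_i(\phi)=\int_\Omega\Big[|\nabla\nu|^2\varphi_i\psi\frac\phi U-\nabla(\varphi_i\psi)\cdot\nabla\frac\phi U\Big]d\mu.
\]
On $\spt\psi\setminus\Omega$ we have $\zeta=1$. So \eqref{ext} implies
\begin{equation}\label{lower}
\sum_i\cB_i\le\tfrac14(1+C\beta)\,\bI+C\bE,
\end{equation}
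where the constant multiplying $\beta$ does not depend on $\beta$.

\begin{lemma}\label{gain}
Every cell satisfies $\cB_i\ge-C_*S_i$. Along a tame sequence of cells that meet $\{\zeta>0\}$,
\[
\liminf\frac{\cB_i}{S_i}\ge q\,\bar\varphi\sum_\pm\frac{P_\pm}{d_\pm}f_0\big(f_0+\min\{f_0,f_\pm\}\big)-\eps.
\]
Here $f_0$ and $f_\pm$ are the limits of $f(\ell)/F(\log\tau_i)^{1/2}$ on the own plane and on the adjacent planes, and a term with $d_\pm=\infty$ is zero.
\end{lemma}
\begin{proof}
Let $0\le\varrho\le1$ be a cutoff equal to $1$ on $2Q_i$, and let $\phi_\varrho=\mathcal E(\varrho\psi U)$. In $2Q_i$ the function $\phi-\phi_\varrho\ge0$ solves the linearized equation in $\Omega$ and vanishes outside $\Omega$. It is therefore a weak subsolution, and
\[
\cB_i(\phi)-\cB_i(\phi_\varrho)=-\cQ(\varphi_i\psi U,\phi-\phi_\varrho)\ge0.
\]
If $\spt\varrho\subset4Q_i$, the energy of $\phi_\varrho$ in $\Omega$ is at most that of $\varrho\psi U$, hence at most $C_*S_i$. This proves the first assertion.

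For a tame sequence take $\varrho=\chi(|x-x_i|/\rho\tau_i)$. Let first $\tau_i\to\infty$ and then $\rho\to\infty$. Consider the upper gap, of width $d=d_+<\infty$. By Lemma \ref{tame}(a), the part of $\Omega$ in it converges to a slab whose faces lie within $C\delta d$ of the two planes. The normalized functions $\phi_\varrho$ are bounded in $H^1_{loc}$ of the gap, and $\cB_i(\phi_\varrho)/S_i$ passes to the weak limit. As $\rho\to\infty$, these limits increase to the bounded solution $\bar\phi(x_n)$ of the linearization of \eqref{ode} in the slab, with boundary values $f_0|t'|$ and $f_+|t'|$.

Measure $x_n$ from the middle of the gap. Two solutions of the linearized equation are $t'$ and
\[
j=\frac2d\Big(x_nt'+\frac2{m-2}\,t\Big).
\]
The values $j_1,j_2$ of $j/|t'|$ on the two faces tend to $1$ as $\delta\to0$, uniformly by scaling. Matching the boundary values gives
\[
\bar\phi=\frac{f_0+f_+}{j_1+j_2}\,j+\text{const}\cdot t'.
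\]
In the lower half of the gap $U=-t'$, and the Wronskian $U^2(\bar\phi/U)'$ is constant. At $x_n=0$ we have $tt''=mP_+$, so
\[
U^2(\bar\phi/U)'=\frac{f_0+f_+}{j_1+j_2}\,t''(0)j(0)=\frac{2(f_0+f_+)}{j_1+j_2}\cdot\frac{qP_+}{d}.
\]
The contribution of this gap to the limit of $\cB_i(\phi_\varrho)/S_i$ is this constant, times $f_0$, times the integral of $\varphi_i$ over the lower face. That integral is $\bar\varphi+O(\delta)$. If $d=\infty$, then $\bar\phi=f_0U$ and the contribution is zero. The lower gap is treated in the same way.
\end{proof}

\subsection{The final inequality}
We claim that, for large $L$, every cell satisfies
\begin{equation}\label{cell}
\cB_i\ge-C\eps\cM_iS_i,\qquad\cA_i\le3.6\,\cB_i+C\eps\cM_iS_i.
\end{equation}
Suppose that this fails along a sequence with $L\to\infty$. Recall that $\cB_i=0$ if $\log\tau_i\le L/4$, and that $|\cA_i|\le C_*S_i/L$ if $\log\tau_i\le3L/4$. Also $\cA_i\le C_*S_i$ and $\cB_i\ge-C_*S_i$ always hold. So the sequence must be tame, and Lemma \ref{gain} gives the first inequality. It remains to check the second one when $\log\tau_i\ge3L/4$. In that case $f^2=F$ at the relevant scales, and $f_0^2=F_0$.

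Suppose that $d_+<\infty$, and let $0<a_1<a_2<\cdots$ be the planes above the own plane. On $\{x_n=a_1\}$ the limit of $\Phi_\lambda$ is at least
\[
\sigma b_s\Big(a_1^{-\Lambda}+\sum_{l\ge2}(a_l-a_1)^{-\Lambda}\Big)\ge\kappa_+\Phi^0(0).
\]
Hence $\ell(a_1)\le\ell(0)-\Lambda^{-1}\log\kappa_++Cs^{-2}$. Since $0\le\gamma\le2\alpha$ and $\Lambda\ge\alpha$, we obtain $f_+\ge(1-\beta)\kappa_+f_0$. The same holds for $f_-$. Lemma \ref{gain} now gives
\[
\liminf\cB_i/S_i\ge2q(1-\beta)\,\bar\varphi F_0\Gamma-\eps.
\]
We compare this with \eqref{Alim}. Since $4\alpha/2q=3.5$ and $\beta$ is small, \eqref{cell} follows.

Next we combine \eqref{upper}, \eqref{lower}, \eqref{cell} and Lemma \ref{schur}. Because $3.6<4$, we can absorb $\bI$ and find
\begin{equation}\label{margin}
\bI+\sum_i\cB_i^+\le\frac Cs\bK+C\eps\bD+C\bE.
\end{equation}
By Lemmas \ref{tame}(b) and \ref{gain}, for small $\eps$ and large $L$, each cell with $\cM_i\le M$ and $\log\tau_i\ge3L/4$ has a neighbor with $\cB_{i'}\ge cS_{i'}$. Indeed, in the limit we can choose a cell with $\bar\varphi\ge c$ on a boundary plane of the gap given by Lemma \ref{tame}(b). So \eqref{most} gives
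\[
\sum\gamma_i^2S_i\le C\sum\cB_i^++CL^{-2}\bS+\bE.
\]
Inserting this and \eqref{margin} in \eqref{rough}, we arrive at
\[
\bK\le\frac Cs\bK+C\eps\bD+C\bE.
\]
We now fix $s$ large, and then $\eps$ small according to Lemma \ref{tame}(c). It follows that $\bD\le C_s\bE$. In particular, for all $R\ge\tau(0)$,
\[
\int w\,\tau^{-q-2}\le\frac{C_s}{R^2}\int w\,\tau^{-1}.
\]

All parameters except $R$ are now fixed, and $F(\log\tau)\le C'\tau^{-2\alpha}$ with $C'$ independent of $R$. The region where $2C_s\tau^{q+1}\le R^2$ is absorbed on the left. On the remaining region we use the lower bound for $\tau$ and $\int\eta^2\le CR^n$. This gives
\[
\int F(\log\tau)\,\tau^{-q-2}\eta^2\le C''R^{\,n-2-\frac{2(2\alpha+1)}{q+1}}=C''R^{\,n-2-\frac{7q+2}{q+1}}.
\]
Since $q>2$ and $n\le7$, the exponent is negative. The left side is positive and increases with $R$, so letting $R\to\infty$ gives a contradiction. Theorem \ref{main} is proved.\qed

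\section{Proof of Theorem~\ref{main2}}
We follow the classical reduction of \cite{AAC,JM,S}, in the form used in \cite{OAI}. The function $\partial_nu$ is a positive solution of the linearized equation, so $u$ is stable. By Theorem \ref{main} we may assume that $n=8$. By Lemma \ref{one} it suffices to prove that $\Theta(0,\infty)=1$.

\begin{lemma}\label{min}
The solution $u$ minimizes $J$ in every ball, among functions with values in $[-1,1]$ and the same boundary data.
\end{lemma}
\begin{proof}
The limits $u^\pm(x')=\lim_{x_n\to\pm\infty}u(x)$ are stable solutions in $\R^7$. By Theorem \ref{main}, each of them is $\pm1$ or $g(\omega\cdot x'-b)$. Each is a minimizer in $\R^8$. This is clear for $\pm1$. For $g(\omega\cdot x'-b)$ it follows from the inequality
\[
\tfrac12|\nabla\phi|^2+W(\phi)\ge\partial_\omega\int_{-1}^\phi\sqrt{2W},
\]
which is an equality for that function. Hence replacing a competitor $\phi$ by $\max\{u^-,\min\{\phi,u^+\}\}$ does not increase its energy. Finally, by \cite[Theorem 4.4]{AAC}, a bounded monotone solution for a $C^2$ potential minimizes among competitors that lie between $u^-$ and $u^+$.
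\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Comparison with a function equal to $1$ in $B_{r-1}$ gives $J(u,B_r)\le Cr^N$. Thus $0<\Theta(0,\infty)<\infty$.

We use the $\Gamma$-convergence theorem \cite{Mo87}, which does not require nondegenerate wells. Along a sequence $r_j\to\infty$, the functions $u(r_jx)$ converge in $L^1_{loc}$ to $1_E-1_{E^c}$. The set $E$ minimizes perimeter, and the rescaled energy measures converge to $\sigma$ times its perimeter measure. As usual, the last two facts follow by gluing a recovery sequence $\phi_j$ to $u$ across a spherical shell of unit width. Since $W$ is Lipschitz, the gluing costs at most $C\int(e(u)+e(\phi_j)+|u-\phi_j|)$ over the shell. For a suitable shell this is $o(r_j^N)$.

The area ratios of $\partial E$ about the origin all equal $\Theta(0,\infty)$, so $\partial E$ is a cone. Singular points of minimizing boundaries in $\R^8$ are isolated \cite{Gi}. Hence the link of $\partial E$ is a smooth minimal hypersurface of the sphere, and it is connected by Frankel's theorem. On the link, the last component $\nu_8$ of the inner normal is nonnegative and satisfies $\Delta\nu_8+|A|^2\nu_8=0$.

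If $\nu_8\not\equiv0$, then $\nu_8>0$, and integration gives $A\equiv0$. If $\nu_8\equiv0$, then $E$ is a cylinder, so its vertex cannot be an isolated singular point. In both cases $\partial E$ is a hyperplane. Therefore $\Theta(0,\infty)=1$, and Lemma \ref{one} completes the proof.
\end{proof}

\end{document}
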